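# Translation of discrete series and the Plancherel formula for complex spherical spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuit and Sayag determined the Plancherel decomposition of the most continuous part of $L^2(Z)$ for a unimodular real spherical space $Z$. We prove that for complex spherical spaces this part is all of $L^2(Z)$. We also prove the ellipticity criterion for the existence of discrete series, conjectured by Krötz, Kuit, Opdam and Schlichtkrull, for all unimodular absolutely spherical spaces. Both results follow from a translation principle for discrete series. No classification is used.

## 1. Introduction

Let $G\supset H$ be real algebraic groups with $G$ connected and reductive, and suppose that $Z=G(\mathbb R)/H(\mathbb R)$ is unimodular. We call $Z$ *absolutely spherical* if its complexification $X$ is a spherical variety. This includes the *complex spherical spaces*, which are homogeneous spherical varieties over $\mathbb C$ regarded as real spaces.

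Let $A_E$ be the identity component of the real points of the maximal split torus in $\operatorname{Aut}_G(X)$. A *twisted discrete series* is an irreducible subrepresentation of the space of functions that transform under $A_E$ by a normalized unitary character and are square integrable modulo $A_E$.

### Known results

For real spherical $Z$, Delorme, Knop, Krötz and Schlichtkrull [DKKS] constructed a surjective Bernstein morphism
$$\bigoplus_I L^2_{\rm tds}(Z_I)\longrightarrow L^2(Z).\tag{1.1}$$
The source consists of the twisted discrete spectra of the boundary degenerations, indexed by sets $I$ of spherical roots. The image of the summand $I=\emptyset$ is the most continuous part. Kuit and Sayag [KS] constructed an explicit unitary Fourier transform, in their notation
$$L^2_{\rm mc}(Z)\ \xrightarrow{\sim}\ \widehat{\bigoplus_{\xi}}\int^\oplus_{i(\mathfrak a/\mathfrak a_{\mathfrak h})^*_+}V^*(\xi)\otimes\operatorname{Ind}_{\overline Q}^G(\xi\otimes\lambda\otimes1)\,d\lambda.\tag{1.2}$$
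They observed that the conjecture [KKOS1, (1.3)] would imply $L^2_{\rm mc}(Z)=L^2(Z)$ for complex $Z$. Delorme's scattering theorem [De] is likewise conditional on a conjecture about twisted discrete series.

It is conjectured in [KKOS1, (1.2)] that $Z$ has discrete series if and only if the elliptic elements have nonempty interior in $\mathfrak h_{\mathbb R}^\perp$. Sufficiency is proved in [DKKS, Theorem 12.1], and more generally by Harris and Oshima [HO], who ask about the converse. Necessity is known for symmetric spaces [OM]. Maeda and Oshima [MO] prove non-existence of discrete series for certain spaces with $L^2(Z)\subset L^2(G(\mathbb R))$. To our knowledge, both problems were open for general spherical varieties.

### New results

**Theorem A.** *Let $Z$ be a unimodular complex spherical space.*

1. *If $Z$ has at least one spherical root, then it has no twisted discrete series.*
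2. *$L^2(Z)=L^2_{\rm mc}(Z)$. Thus (1.2) is the complete Plancherel decomposition of $L^2(Z)$.*

**Theorem B.** *A unimodular absolutely spherical space has discrete series if and only if the elliptic elements have nonempty interior in $\mathfrak h_{\mathbb R}^\perp$.*

The new implication in Theorem B is "only if". We do not treat real spherical spaces that are not absolutely spherical.

Twisted and untwisted discrete series pull back to finite covers, so we assume from now on that $H$ is Zariski connected. Let $\Lambda$ be the weight lattice of $X$. Characters of the algebra of invariant differential operators have parameters $\lambda\in\Lambda\otimes\mathbb C$ (see §2). Let $\mathfrak e\subset\Lambda\otimes\mathbb R$ be the annihilator of $\operatorname{Lie}A_E$.

**Theorem C.** *Let $Z$ be unimodular and absolutely spherical, and let $\lambda$ be the parameter of a twisted discrete series. There is an open cone $\mathcal C\subset\mathfrak e$ containing $\operatorname{Re}\lambda$ such that $\lambda+\nu$ is the parameter of a twisted discrete series for every $\nu\in\mathcal C\cap\Lambda$.*

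The plan of moving a discrete series to generic infinitesimal character was carried out for groups in [KKOS2] and proposed there for spherical spaces. The main difficulty is to show that translation does not annihilate the given eigenfunction. We reduce this to parameters on one line segment, where we use the maximum principle on the Riemannian symmetric space of $G(\mathbb C)$. We also use Vogan's length argument for translation in the weakly fair range [Vo], the tensoring argument of Beilinson and Bernstein [BB], and Wallach's method of improving estimates [Wa].

## 2. Preliminaries

In §§2–6, $G$ and $H$ denote the complex groups. Thus $H$ is connected, and $X=G/H$ is spherical with an invariant volume form $\omega$. For standard facts on spherical varieties see [Ti].

The local structure theorem gives a parabolic subgroup $Q=LU$ with open orbit $X^\circ=QH/H\cong U\times A$. Here $A=L/(L\cap H)$ is a torus with character lattice $\Lambda$, of rank $r$. We choose positive roots so that **the roots of $\mathfrak u$ are negative**, and write $\rho_G=\rho+\rho_L$.

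Fix an invariant bilinear form on $\mathfrak g$ that is rational and positive on cocharacters, and write $|\kappa|^2=\langle\kappa,\kappa\rangle$ even for complex $\kappa$. Identify $\mathfrak a$ with the orthogonal complement of $\mathfrak l\cap\mathfrak h$ in $\mathfrak l$. Then $\rho_L\perp\mathfrak a^*$. The ideal $\mathfrak b=\mathfrak u\oplus\mathfrak a$ of $\mathfrak q$ is complementary to $\mathfrak h$ in $\mathfrak g$.

Put $f^\chi(uaH)=a^\chi$. Let $\Lambda^+$ be the set of $\chi\in\Lambda$ for which $f^\chi$ is regular on $X$. Let $F_\chi$ be the simple $G$-module with extremal weight $\chi$. For $\chi\in\Lambda^+$ it contains an $H$-fixed vector $v_\chi\ne0$, and $f^\chi$ is a coordinate of $gv_\chi$.

Evaluating $\omega$ on a basis of $\mathfrak b$ gives a regular function that vanishes exactly off $X^\circ$ and is proportional to $f^{2\rho}$. Consequently:

- $X$ is quasi-affine, and $\omega=f^{2\rho}\,du\,da$ on $X^\circ$;
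- $2\rho\in\Lambda^+$, and $\chi+2n\rho\in\Lambda^+$ for every $\chi\in\Lambda$ and all large $n$.

Let $\Sigma$ be the set of spherical roots. The valuation cone $\mathcal V=\{Y\in\mathfrak a_{\mathbb R}:\sigma(Y)\le0\text{ for }\sigma\in\Sigma\}$ is a chamber for the little Weyl group $W$. It contains the antidominant elements of $\mathfrak a_{\mathbb R}$, so
$$(w\rho)(Y)\ge\rho(Y)\qquad(w\in W,\ Y\in\mathcal V).\tag{2.1}$$

Put $N=\mathcal U(\mathfrak g)/\mathcal U(\mathfrak g)\mathfrak h\cong\mathcal U(\mathfrak b)$, and let $\partial$ denote right differentiation on $G$. The algebra of invariant differential operators on $X$ is $\mathbb D=N^{\mathfrak h}$. It acts on $N$ from the right. Let $S=\mathbb C[\mathfrak a^*]$, with variable $s$ and fraction field $\mathbb K$. By Knop [Kn], the formula
$$zf^{s-\rho}=\gamma(z)(s)f^{s-\rho}$$
defines an isomorphism of filtered algebras $\gamma:\mathbb D\to S^W$.

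An eigenfunction has *parameter* $\lambda$ if its eigenvalues are $\gamma(z)(\lambda)$. The corresponding quotient $N_\lambda$ of $N$ has infinitesimal character $\lambda+\rho_L$. We normalize the Casimir element $\Omega$ to act by $|\kappa|^2-|\rho_L|^2$ at infinitesimal character $\kappa$. It then acts on $N_\lambda$ by $|\lambda|^2$.

**Lemma 2.1.** *Let $h_1=1,h_2,\dots,h_{|W|}$ be a homogeneous basis of $S(\mathfrak a)$ over $S(\mathfrak a)^W$. Then $N$ is free over $\mathcal U(\mathfrak u)\otimes\mathbb D$ with basis $(h_i)$.*

*Proof.* Consider the multiplication map $\mathcal U(\mathfrak u)\otimes\operatorname{span}(h_i)\otimes\mathbb D\to N$. Its associated graded map is a map of graded free $S(\mathfrak u)$-modules. By Knop's theorem it is bijective modulo $\mathfrak u$, hence bijective. ∎

We use the standard equivalence $M\mapsto G\times^HM$ between $(\mathfrak g,H)$-modules and weakly $G$-equivariant $\mathcal D_X$-modules. It sends $N$ to $\mathcal D_X$ and commutes with tensoring by finite-dimensional $G$-modules.

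## 3. Estimates at the boundary

Let $\overline X$ be a smooth toroidal embedding of $X$. It is covered by the $G$-translates of a chart $U\times\overline A$, where $\overline A$ is a toric variety. Its boundary has normal crossings. The sheaf $\mathcal D_{\log}$ of logarithmic differential operators is generated by $\mathcal O_{\overline X}$ and $\mathfrak g$.

A prime boundary divisor $D$ determines $Y_D\in\mathcal V$ by $\operatorname{ord}_Df^\chi=\chi(Y_D)$. Let $t_D$ be a local equation of $D$. The Euler field $\vartheta_D=t_D\,\partial/\partial t_D$ is well defined modulo $t_D\mathcal D_{\log}$. On the chart it is represented by the action of $Y_D$ on $\overline A$. Define $z_k\in\mathbb D$ by
$$B_D(x,s)=\prod_{w\in W}\bigl(x-(ws-\rho)(Y_D)\bigr)=\sum_kx^k\gamma(z_k)(s).$$

**Lemma 3.1.** *We have $\mathbb D\subset\mathcal D_{\log}$ and $\sum_k\vartheta_D^kz_k\in t_D\mathcal D_{\log}$.*

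*Proof.* The simple submodule of $\mathbb C[X]$ generated by $f^\chi$ consists of eigenfunctions with parameter $\chi+\rho$. Its nonzero elements have order $\chi(Y_D)$ along $D$, and $\vartheta_D-\chi(Y_D)$ raises that order. The order of any regular function is the minimum of the orders of its isotypic components.

So each operator $P$ in the statement satisfies $\operatorname{ord}_DP\phi\ge\operatorname{ord}_D\phi+j$ on $\mathbb C[X]$, with $j=0$ and $j=1$ respectively. This inequality extends to $\mathbb C[X^\circ]$, because $f^{-2n\rho}P(f^{2n\rho}\phi)$ is polynomial in $n$. Hence $P\in t_D^j\mathcal D_{\log}$ along $D$. Since $\mathcal D_{\log}$ is locally free, checking along each divisor suffices. ∎

Now suppose that $G,H,\overline X$ are defined over $\mathbb R$, and that distinct conjugate boundary divisors are disjoint. Projective embeddings of this kind exist: take the barycentric subdivision of a smooth projective Galois-stable fan, and use descent [Hu].

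Near a real point we then have real coordinates $(t_1,\dots,t_k,y)$, with boundary divisors $t_i=0$ and associated elements $Y_i\in\mathcal V$. From the charts we obtain, for $gH$ near this point,
$$\|gv_\chi\|\asymp\prod_i|t_i|^{\chi(Y_i)},\qquad|\omega|\asymp\prod_i|t_i|^{2\rho(Y_i)-1}\,dt\,dy.\tag{3.1}$$

Call $u\in C^\infty(X(\mathbb R))$ *moderate* if locally there is an $n$ such that $Pu=O(|t_1\cdots t_k|^{-n})$ for all $P\in\mathcal D_{\log}$. At a real point $p$ lying on exactly one boundary divisor $D$, let $\operatorname{ord}_pu$ be the supremum of the numbers $e$ such that, on some neighbourhood of $p$, all $Pu$ are $O(|t_D|^e)$.

For $\vartheta=t\,\partial/\partial t$ and $t>0$ we have
$$u(t)=t^a\Bigl(t_0^{-a}u(t_0)+\int_{t_0}^tx^{-a}\,(\vartheta-a)u(x)\,\frac{dx}x\Bigr).\tag{3.2}$$
Let $t_0\to0$ if $\operatorname{Re}a<\operatorname{ord}_pu$, and keep $t_0$ fixed otherwise. For moderate $u$ this gives
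$$\operatorname{ord}_p\bigl((\vartheta_D-a)u\bigr)=\operatorname{ord}_pu\quad\text{unless }\operatorname{Re}a=\operatorname{ord}_pu.\tag{3.3}$$

**Lemma 3.2.** *Let $u$ be a moderate eigenfunction with parameter $\lambda$.*

1. *Put $e_i=\min_w\operatorname{Re}(w\lambda-\rho)(Y_i)$. Locally there is an $n$ such that $Pu=O\bigl(\prod_i|t_i|^{e_i}\,|\log|t_i||^n\bigr)$ for all $P\in\mathcal D_{\log}$.*
2. *All $Pu$ are locally square integrable on $\overline X(\mathbb R)$ with respect to $|\omega|$ if and only if $\operatorname{ord}_pu>-\rho(Y_D)$ for all $p$ and $D$ as above.*

*Proof.* Suppose that all $Pu$ are $O(|t_1|^{e'}\varpi)$, where $\varpi$ is a weight in the other variables, and let $e\le e'+1$. Suppose also that $Pu=o(|t_1|^{\operatorname{Re}a})$, pointwise in the other variables, for every root $a$ of $B_{D_1}(x,\lambda)$ with $\operatorname{Re}a<e$. We claim that all $Pu$ are $O(|t_1|^e|\log|t_1||^{|W|}\varpi)$.

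We may take $P$ to be a monomial in the $\vartheta_i$ and $\partial/\partial y_j$. By Lemma 3.1, $B_{D_1}(\vartheta_1,\lambda)Pu=O(|t_1|^e\varpi)$. Remove the factors $\vartheta_1-a$ one at a time using (3.2), with $t_0\to0$ exactly when $\operatorname{Re}a<e$. Each step costs at most one logarithm. This proves the claim.

Repeating the claim in each variable proves (1). For (2), choose $e_i>-\rho(Y_i)$ so close to $-\rho(Y_i)$ that no root has real part strictly between them. Either condition in (2) implies $Pu=o(|t_i|^{-\rho(Y_i)})$ pointwise; for the first condition this is Sobolev's inequality in the variable $\log|t_i|$. The claim then gives the estimate in (1) with these new exponents. By (3.1), that estimate implies both conditions. ∎

## 4. The modules $N_\lambda$ in families

For a localization $R$ of $S$ and $\mu\in\Lambda$, put $N_R(\mu)=N\otimes_{\mathbb D}R$, where $z$ acts on $R$ by $\gamma(z)(s+\mu)$. This is a free $R$-module. Write $N_R=N_R(0)$.

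### 4.1. Sheaves on the flag variety

Let $\mathcal B=Q\backslash G$, and let $j:\mathcal B^\circ\to\mathcal B$ be the inclusion of the open $H$-orbit. The Lie algebra $\mathfrak g$ acts by right differentiation on
$$\mathcal I_R=(j_*\mathcal O_{\mathcal B^\circ}\otimes R)\,f^{s-\rho}.$$
Write $I_R=\Gamma(\mathcal I_R)$. Let $\mathcal O(\mu)$ be the sheaf of functions satisfying $\phi(qg)=q^\mu\phi(g)$. For a $\mathfrak g$-stable $\mathcal O\otimes R$-submodule $\mathcal M\subset\mathcal I_R$, put $\mathcal M(\mu)=\mathcal O(\mu)\otimes\mathcal M$.

A $Q$-composition series of a finite-dimensional $G$-module $F$ gives the following standard filtration.

**(F)** *The sheaf $F\otimes\mathcal M(\mu)$ has a $\mathfrak g$-stable filtration indexed by the simple $L$-constituents of $F$. The subquotient for a constituent of highest weight $\xi$ is the tensor product of $\mathcal M(\mu)$ with the corresponding homogeneous vector bundle. It has infinitesimal character $s+\mu+\xi+\rho_L$. If $\xi\in\Lambda$, it is $\mathcal M(\mu+\xi)$.*

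Let $\ell_i(\chi)$ be the orders of $f^\chi$ along the components of $\mathcal B\setminus\mathcal B^\circ$. Then $\ell_i(\rho)>0$. Let $\mathcal J$ be the ideal sheaf of this reduced divisor. For $n\in\mathbb Z$, let $\mathcal M^n_R\subset\mathcal I_R$ be the $\mathfrak g$-stable submodule generated by $\mathcal J^nf^{s-\rho}$.

Sabbah and Gyoja [Sa, Gy] proved that local equations $g_i$ satisfy a Bernstein relation
$$b(x)\prod g_i^{x_i}\in\mathcal D[x]\prod g_i^{x_i+1},$$
where $b$ is a product of factors $\sum a_ix_i+c$, with $a_i\in\mathbb Z_{\ge0}$ not all zero and $c\in\mathbb Q_{>0}$. Hence $\mathcal M_R^n/\mathcal M_R^{n+1}$ is killed by a product of factors
$$\theta(s-\rho)+n\sum a_i+c,\qquad\theta=\sum a_i\ell_i,\tag{4.1}$$
with finitely many pairs $((a_i),c)$, independent of $n$.

Let $\Theta$ consist of these forms $\theta$ and the restrictions to $\mathfrak a^*$ of the positive coroots outside $L$. It is a finite set of rational linear forms, **all positive on $\rho$**.

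Let $\mathfrak p$ be a prime of $S$ and put $R=S_{\mathfrak p}$. By (4.1), $\mathcal M^n_R$ is independent of $n$ for large $n$. Call this sheaf $\mathcal M_R$. We say that $\mathfrak p$ is *geometric* if $N_R\cong\Gamma(\mathcal M_R)$.

Let $\mathfrak p+\mu$ be the prime whose zero set is that of $\mathfrak p$ translated by $\mu$. Substituting $s+\mu$ for $s$ shows that $\mathfrak p+\mu$ is geometric exactly when $N_R(\mu)\cong\Gamma(\mathcal M_R(\mu))$.

**Lemma 4.1.** *The module $N_{\mathbb K}\cong I_{\mathbb K}$ is simple, with endomorphism ring $\mathbb K$. A prime $\mathfrak p$ is geometric in each of the following cases:*

1. *$\mathfrak p$ contains no $\theta-c$ with $\theta\in\Theta$ and $c\in\mathbb Q$;*
2. *$\mathfrak p$ vanishes at $\tau\rho$ for some $\tau\ge1$.*

*Proof.* In both cases $\kappa=s+\rho_L$ is regular and integrally dominant modulo $\mathfrak p$: no positive coroot takes a value in $\mathbb Z_{\le0}$ on it. We first show that
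$$\Gamma(\mathcal OM)=M\quad\text{for every }\mathcal U(\mathfrak g)\otimes R\text{-submodule }M\subset I_R.\tag{4.2}$$

Let $x\in\Gamma(\mathcal OM)$. Put $\nu=2n\rho$ and $F=F_\nu=\Gamma(\mathcal O(\nu))$. For large $n$, Serre's theorem gives $Fx\subset FM$.

Modulo $\mathfrak p$, the weight $\kappa+\nu$ is not Weyl conjugate to $\kappa+\xi$ for any other weight $\xi$ of $F$. By (F), some $\Pi\in Z(\mathfrak g)\otimes R$ therefore acts on $F\otimes I_R$ as a projector with the same kernel as the multiplication map to $\Gamma(\mathcal I_R(\nu))$. Thus $\Pi(F\otimes x)\subset F\otimes M$, and so $(\operatorname{tr}_F\Pi)x\in M$.

The partial trace $\operatorname{tr}_F\Pi$ is central and acts by a rational function of $s$. At $s=\chi+\rho$, with $\chi\in\Lambda^+$ generic, $\Pi$ restricts to the Cartan projection on $F\otimes F_\chi$. The value there is $\dim F_{\chi+\nu}/\dim F_\chi$. By Weyl's formula the function is
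$$\prod_{\alpha>0}\frac{\langle\kappa+\nu,\alpha^\vee\rangle}{\langle\kappa,\alpha^\vee\rangle},$$
which is a unit of $R$. This proves (4.2).

Take $\mathfrak p=0$. If $M\ne0$, then $\mathcal OM$ agrees with $\mathcal I_{\mathbb K}$ on $\mathcal B^\circ$, so it contains some $\mathcal M^n_{\mathbb K}$. By (4.1) it equals $\mathcal I_{\mathbb K}$. Thus $I_{\mathbb K}$ is simple.

The map $N\to I_S$ given by $x\mapsto\partial(x)f^{s-\rho}$ is injective, since an element of its kernel annihilates $\mathbb C[X]$. Tensoring over $S^W$ with $\mathbb K$ embeds $N_{\mathbb K}$ in the sum of the $W$-twists of $I_{\mathbb K}$. So $N_{\mathbb K}$ is semisimple. By flatness its endomorphism ring is $N^{\mathfrak h}\otimes_{\mathbb D}\mathbb K=\mathbb K$. It is therefore simple and isomorphic to $I_{\mathbb K}$.

In both cases of the lemma, $N_R$ is now identified with the submodule of $I_R$ generated by $f^{s-\rho}$. By (4.2) this submodule is $\Gamma(\mathcal M^0_R)$. The factors (4.1) with $n\ge0$ are units, so $\mathcal M_R^0=\mathcal M_R$. ∎

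### 4.2. Translation

Fix $\nu\in\Lambda$. The character $-\nu$ occurs once in $F_\nu^*$. For the highest weight $\xi$ of any other $L$-constituent, put
$$q_\xi(s)=|s+\nu+\xi+\rho_L|^2-|s+\rho_L|^2=2\langle s,\nu+\xi\rangle+|\nu+\xi|^2+2\langle\xi,\rho_L\rangle.$$
Then
$$\operatorname{Re}q_\xi(\lambda)>0\quad\text{if }\operatorname{Re}\lambda\text{ and }\nu\text{ lie in a common closed Weyl chamber of }G.\tag{4.3}$$
Indeed, $\nu+\xi$ is a nonzero sum of roots that are positive for that chamber, and $\xi$ is $L$-dominant.

Let $R_\nu$ be obtained from $S$ by inverting the $q_\xi$. By (F), the operator $x=\Omega-|s|^2$ on $F_\nu^*\otimes N_{R_\nu}(\nu)$ satisfies $x\prod(x-q_\xi)=0$. Its kernel $T_\nu$ is therefore a direct summand, and $x$ is invertible on the complementary summand. On the sheaf $F_\nu^*\otimes\mathcal M(\nu)$, the same kernel is isomorphic to $\mathcal M$. In particular $T_\nu\otimes\mathbb K\cong N_{\mathbb K}$.

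The modules $T_\nu$ and $N_{R_\nu}$ are finitely generated over $\mathcal U(\mathfrak g)\otimes R_\nu$ and projective over the factorial ring $R_\nu$. Clearing denominators and common factors gives homomorphisms
$$\alpha_\nu:N_{R_\nu}\to T_\nu,\qquad\beta_\nu:T_\nu\to N_{R_\nu}$$
that are nonzero modulo every prime element. They generate the respective Hom modules, also after localization. Both of their composites are multiplication by one nonzero element $b_\nu\in R_\nu$.

For a prime $\mathfrak p$ containing no $q_\xi$, and $R=S_{\mathfrak p}$, we obtain two criteria.

**(T1)** *$b_\nu\notin\mathfrak p$ if and only if $N_R$ is isomorphic to a direct summand of $F_\nu^*\otimes N_R(\nu)$.*

**(T2)** *If $\mathfrak p+\nu$ is geometric, then $b_\nu\notin\mathfrak p$ if and only if $\mathfrak p$ is geometric.*

For (T1), note that maps to and from $N_R$ factor through $T_\nu\otimes R$. For (T2), note that the hypothesis gives $T_\nu\otimes R\cong\Gamma(\mathcal M_R)$.

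**Lemma 4.2.** *Suppose that no $q_\xi$ vanishes at $\lambda$. If $N_\lambda$ is simple, or if the specialization of $\beta_\nu$ at $\lambda$ is surjective, then $b_\nu$ does not vanish identically on any hyperplane through $\lambda$.*

*Proof.* Suppose it does. Restrict to a general line through $\lambda$ in the hyperplane, or to $\lambda$ itself if $r=1$. There $\alpha_\nu$ and $\beta_\nu$ are nonzero, and $\alpha_\nu\beta_\nu=0$. Their leading Taylor coefficients at $\lambda$ are nonzero homomorphisms $\alpha_0,\beta_0$ between the fibres, with $\alpha_0\beta_0=0$. Either hypothesis makes $\beta_0$ surjective, a contradiction. ∎

## 5. Two applications of the maximum principle

In this section we regard $G$ as a real Lie group, and $\partial$ denotes holomorphic right differentiation. Choose a maximal compact subgroup $K$ with $\mathfrak a_{\mathbb R}\subset i\mathfrak k$, and $K$-invariant Hermitian norms on the $F_\chi$. On functions on $K\backslash G$ we have $\Omega=\frac14\Delta+|\rho|^2$, where $\Delta$ is the Laplacian.

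Put $v=v_{2\rho}$ and $d(g)=(1+\operatorname{dist}(Kg,K)^2)^{1/2}$. The function $d$ has bounded gradient and bounded Laplacian.

**Lemma 5.1.** *Let $\tau\ge0$, and let $E$ be a simple quotient of $N_{\tau\rho}$ with canonical generator $e$. There is a real smooth function $\Phi\ne0$ on $K\backslash G/H$ such that:*

1. *$\partial(x)\Phi=0$ whenever $x\in\mathcal U(\mathfrak g)$ and $xe=0$;*
2. *for some $n$, $\Phi$ and all its left derivatives are $O(\|gv\|^{\tau-1}d(g)^n)$.*

*Proof.* The infinitesimal character of $E$ is real. Let $\kappa$ be its dominant representative, and let $B$ be the negative Borel subgroup. By [BB], $E$ is the space of sections of a simple $H$-equivariant twisted $\mathcal D$-module on $B\backslash G$. Pull this back to a $\mathcal D_G$-module $\mathcal E$. Then $e$ generates $\mathcal E$ and has left weight $\kappa-\rho_G$ under $\operatorname{Lie}B$.

There are finitely many $B\times H$-orbits on $G$. So $\mathcal E$ is regular holonomic and is the intermediate extension of a local system on one orbit $O$. The image of $\pi_1(B\times H)$ has finite index in $\pi_1(O)$, and it acts by a unitary character because $\kappa$ is real. Hence the local system is unitary.

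By Kashiwara's theorem [Ka], the distribution solutions of $\mathcal E$ form a regular holonomic module on the conjugate manifold, whose de Rham complex is the solution complex of $\mathcal E$. By unitarity this module is $\overline{\mathcal E}$. We obtain a nonzero $\mathcal D\otimes\overline{\mathcal D}$-linear pairing from $\mathcal E\otimes\overline{\mathcal E}$ to distributions, as in [SV].

The distribution $\eta=(e,\bar e)$ is nonzero. It is killed by the annihilator of $e$ and by its conjugate, and it satisfies $\eta(bg)=|b^{\kappa-\rho_G}|^2\eta(g)$. Put
$$\Phi(g)=\int_K\eta(kg)\,dk.$$
The Poisson transform is injective for dominant parameters [Ko, He], so $\Phi\ne0$. Taking its real or imaginary part gives (1).

All left derivatives of a Poisson transform of a distribution are bounded by a fixed power of $\|g\|$. So $\Phi$ is a moderate eigenfunction on the real points of $\operatorname{Res}_{\mathbb C/\mathbb R}X$, with parameter $(\tau\rho,\tau\rho)$. Apply Lemma 3.2(1) on a projective embedding, together with (2.1) and (3.1). This gives (2), since (3.1) also shows that $|\log|t_i||=O(d(g))$. ∎

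We next construct comparison functions. Let $\chi_i\in\Lambda^+$ and $0\ne v_i\in F_{\chi_i}$. Define $m_i(g)\in(i\mathfrak k)^*$ by
$$m_i(g)(Y)=\frac{(Ygv_i,gv_i)}{\|gv_i\|^2}.$$
The function $\log\|gv_i\|^2$ has gradient $2m_i$ and Laplacian $4(\langle\chi_i,\chi_i+2\rho\rangle-|m_i|^2)$. So $\psi=\prod_i\|gv_i\|^{2c_i}$ satisfies
$$\Omega\psi=\Bigl(\bigl|\rho+\sum_ic_i\chi_i\bigr|^2-V\Bigr)\psi,\qquad V=\sum_{i,j}(c_ic_j-\delta_{ij}c_i)\bigl(\langle\chi_i,\chi_j\rangle-\langle m_i,m_j\rangle\bigr).\tag{5.1}$$

The largest eigenvalue of a dominant $Y$ on $F_\chi$ is $\chi(Y)$. If $m_j^+$ is the dominant conjugate of $m_j$, it follows that
$$\langle m_i,m_j\rangle\le\langle\chi_i,m_j^+\rangle\le\langle\chi_i,\chi_j\rangle.$$
It also follows that $|m_i|=|\chi_i|$ exactly when $gv_i$ is a highest weight vector for some Borel subgroup. In particular, if all $c_i<0$, then $V$ is a sum of nonnegative terms with positive coefficients.

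**Proposition 5.2.** *For $0<\tau<1$, the specialization of $\beta_{2\rho}$ at $\tau\rho$ is surjective.*

*Proof.* We may assume $\rho\ne0$. Put $F=F_{2\rho}$ and
$$\zeta_s(x)=\prod_\xi(x-|s+\xi|^2),$$
where $\xi\ne2\rho$ runs through the $L$-constituents of $F$ that are characters in $\mathfrak a^*$. Since $|\xi|\le|2\rho|$, we have $\zeta_{\tau\rho}(|(\tau+2)\rho|^2)\ne0$.

By the proof of Lemma 4.1, $F\otimes N_{\mathbb K}$ is the direct sum of $N_{\mathbb K}(2\rho)$ and the kernel of multiplication. A subquotient in (F) can have an $\mathfrak h$-fixed section only if its fibre has an $\mathfrak l\cap\mathfrak h$-fixed vector, that is, only if $\xi\in\mathfrak a^*$. So $\zeta_s(\Omega)$ kills the $\mathfrak h$-invariants of that kernel. Therefore
$$1\longmapsto\zeta_s(\Omega)(v\otimes1)$$
defines a homomorphism $N_S(2\rho)\to F\otimes N_S$. Over $R_{2\rho}$, its adjoint factors through a multiple of $\beta_{2\rho}$.

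Suppose the proposition fails. Let $E$ be a simple quotient of the cokernel. Then $\zeta_{\tau\rho}(\Omega)(v\otimes e)=0$ in $F\otimes E$, so the function of Lemma 5.1 satisfies
$$\zeta_{\tau\rho}(\Omega)\bigl(\Phi(g)\,gv\bigr)=0.\tag{5.2}$$

Put $\psi=\|gv\|^{\tau-1}$. For $\varepsilon>0$, the function $|\Phi|/(\psi e^{\varepsilon d})$ tends to zero at infinity on $K\backslash G$. Let $g_\varepsilon$ be a maximum point. At that point, (5.1) gives
$$\tau^2|\rho|^2=\frac{\Omega\Phi}{\Phi}\le\frac{\Omega(\psi e^{\varepsilon d})}{\psi e^{\varepsilon d}}=\tau^2|\rho|^2-V(g_\varepsilon)+O(\varepsilon).$$
Thus $V(g_\varepsilon)\to0$. Along a sequence $\varepsilon\to0$, the unit vectors $v_\varepsilon=g_\varepsilon v/\|g_\varepsilon v\|$ converge to a highest weight vector $v_\infty$.

The eigenfunctions $\Phi_\varepsilon(g)=\Phi(gg_\varepsilon)/\Phi(g_\varepsilon)$ satisfy
$$|\Phi_\varepsilon(g)|\le\|gv_\varepsilon\|^{\tau-1}e^{\varepsilon d(g)}.$$
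By elliptic estimates a subsequence converges in $C^\infty$ to an eigenfunction $\Phi_\infty$. We have $\Phi_\infty(g)\le\|gv_\infty\|^{\tau-1}$, with equality at $g=1$. By (5.1) both sides have the same eigenvalue. The strong maximum principle shows that they are equal.

Equation (5.2) passes to the limit. So $\zeta_{\tau\rho}(\Omega)$ kills $\|gv_\infty\|^{\tau-1}gv_\infty$. Under $\partial$, this function is a highest weight vector of weight $(\tau+1)\rho$. Hence $\Omega$ acts on it by $|(\tau+2)\rho|^2$, a contradiction. ∎

**Proposition 5.3.** *The module $N_0$ is simple.*

*Proof.* Let $E$ be a simple quotient of $N_0$, and let $\Phi$ be given by Lemma 5.1. Then $\Omega\Phi=0$, and $\Phi$ is tempered in the sense of [DKS]. (Their $\rho_Q$ is our $-2\rho$.)

We recall what we need from [DKS, Theorem A, Remark B, and transitivity of constant terms]. For $I\subset\Sigma$, the boundary degeneration $X_I=G/H_I$, with $H_I$ connected, is a unimodular complex spherical space. It has the same $Q,\mathfrak a,\rho$ as $X$, and its set of spherical roots is $I$. The space $\mathfrak a_I=\bigcap_{\sigma\in I}\ker\sigma\subset\mathfrak a_{\mathbb R}$ acts on it from the right. Every point of $X_I$ has the form $gaH_I$, with $g$ in a fixed compact set and $\sigma(\log a)\ge0$ for $\sigma\in I$.

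A tempered $Z(\mathfrak g)$-finite function $\Phi$ has tempered constant terms $\Phi_I$ on $X_I$, with the following properties.

- The maps $\Phi\mapsto\Phi_I$ are $G$-equivariant and transitive.
- The right $\mathfrak a_I$-translates of $\Phi_I$ span a finite-dimensional space with weights in $-2\rho+i\mathfrak a_I^*$.
- Let $Y\in\mathfrak a_I$ be positive on $\Sigma\setminus I$. For $g$ in a compact set, $\log a\in-\mathcal V$ and $x\ge0$,
$$|(\Phi-\Phi_I)(ga\exp xY)|\le C\,(a\exp xY)^{-2\rho}e^{-\epsilon x}(1+\|\log a\|)^n.\tag{5.3}$$

The same holds with $X_I$ in place of $X$. These properties determine the constant terms, which therefore commute with the right action of $\mathfrak a_I$ on $X_I$.

*Step 1: a vanishing statement.* Let $I\ne\emptyset$. Let $\Psi$ be a tempered $Z(\mathfrak g)$-finite function on $K\backslash X_I$ with $\Omega\Psi=0$, which transforms under $\mathfrak a_I$ by a weight in $-2\rho+i\mathfrak a_I^*$. Suppose that $a^{2\rho}\Psi_J(ga)$ is bounded in the polar coordinates above for every $J\subsetneq I$. We claim that $\Psi=0$.

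Write $\log a$ modulo $\mathfrak a_I$ in the basis dual to $I$, and apply (5.3) along the ray with the largest coefficient. This shows that $a^{2\rho}\Psi(ga)$ is bounded.

Let $\chi$ be a positive multiple of $\sum_{\sigma\in I}\sigma$ in the weight lattice of $X_I$. For large $n$ there are $H_I$-fixed vectors $v_\pm\ne0$ in $F_{2n\rho\pm\chi}$. Put
$$\psi=(\|gv_+\|\,\|gv_-\|)^{-1/(2n)},\qquad\ell=\log\frac{\|gv_+\|}{\|gv_-\|}.$$
In polar coordinates, $\psi\asymp a^{-2\rho}$ and $\ell=2\chi(\log a)+O(1)$. So $\ell$ is $\mathfrak a_I$-invariant, bounded below, unbounded above, and proper modulo $\exp\mathfrak a_I$.

Apply (5.1) with $c_\pm=-\frac1{4n}\pm\frac\delta2$, and differentiate at $\delta=0$. We get
$$\Omega\psi=-V\psi,\qquad\Omega(\ell\psi)=-(V\ell+V')\psi.$$
Here $|V'|\le CV$, because $V'$ is a linear combination of the nonnegative terms that make up $V$. For large $C'$, the function $\varphi=(C'+\ell)\psi$ is therefore positive and satisfies $\Omega\varphi\le0$.

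The function $|\Psi|/\varphi$ is $\mathfrak a_I$-invariant and tends to zero as $\ell\to\infty$. If $\Psi\ne0$, then after multiplying $\Psi$ by a scalar, $\operatorname{Re}\Psi/\varphi$ attains a positive maximum on $K\backslash G$. The strong maximum principle makes it constant, which is impossible. This proves the claim.

*Step 2: the leading polynomial.* We have $G=K\exp(\mathfrak a_{\mathbb R})H_\emptyset$. Write $\Phi_\emptyset(\exp Y)=e^{-2\rho(Y)}p(Y)$. Then $p$ is an exponential polynomial with unitary characters. It is harmonic because $\Omega\Phi_\emptyset=0$. Hence it is a polynomial.

Choose $I$ minimal with $\Phi_I\ne0$. If $I\ne\emptyset$, an $\mathfrak a_I$-eigenvector in the span of the translates of $\Phi_I$ contradicts Step 1. So $p\ne0$. Let $p_k$ be its homogeneous part of top degree $k$.

Suppose that $p_k(Y)\ne0$ for some $\sigma\in\Sigma$ and $Y\in\ker\sigma$. Apply the real right derivative $(Y+2\rho(Y))^k$ to $\Phi_{\{\sigma\}}$. The result has constant term $k!\,p_k(Y)e^{-2\rho}\ne0$. Any $\mathfrak a_{\{\sigma\}}$-eigenvector in the span of its translates has constant term proportional to $e^{-2\rho}$. This again contradicts Step 1.

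So the harmonic polynomial $p_k$ vanishes on every wall $\ker\sigma$. By the reflection principle it is $W$-anti-invariant. Therefore $k\ge m$, where $m$ is the number of reflections in $W$.

*Step 3: coinvariants.* Identify $N/\mathfrak uN=S(\mathfrak a)$ with $S$ by evaluation at $s-\rho$. Then $N_0/\mathfrak uN_0=S/(S^W_+)$, and $E/\mathfrak uE=S/\mathfrak i$ for an ideal $\mathfrak i\supset(S^W_+)$.

Let $h\in\mathfrak i$, and lift it to $x\in\mathcal U(\mathfrak b)$ with $xe=0$. Choose $Y\in\mathfrak a_{\mathbb R}$ positive on $\Sigma$ and negative on the roots of $\mathfrak u$. Evaluate $\partial(x)\Phi=0$ at $a\exp tY$, rewrite it using left derivatives, and let $t\to\infty$. The terms in $\mathfrak u\,\mathcal U(\mathfrak b)$ are exponentially contracted by $\operatorname{Ad}(\exp tY)$. Temperedness and (5.3) give $h(\frac12\nabla)p=0$.

If $\mathfrak i\ne(S^W_+)$, then its image contains the socle of the coinvariant algebra. So $\mathfrak i$ contains all homogeneous polynomials of degree $m$, which forces $k<m$. Hence $\mathfrak i=(S^W_+)$, and the kernel $E'$ of $N_0\to E$ lies in $\mathfrak uN_0$.

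*Step 4: conclusion.* By Lemma 2.1, $\bigcap_j\mathfrak u^jN_0=0$. If $E'\ne0$, choose $j\ge1$ maximal with $E'\subset\mathfrak u^jN_0$. Then $E'/\mathfrak uE'$ has a nonzero image in the finite-dimensional $\mathfrak l$-module $\mathfrak u^jN_0/\mathfrak u^{j+1}N_0$.

A simple constituent of this image has highest weight $\xi-\rho$, where $\xi$ is a sum of $j$ roots of $\mathfrak u$. In particular $\xi$ is nonzero and $L$-dominant. The Casimir element acts on that constituent by $|\xi|^2+2\langle\xi,\rho_L\rangle>0$. But it acts by zero on $E'$. So $E'=0$. ∎

## 6. The algebraic translation theorem

**Theorem 6.1.** *Let $\lambda\in\mathfrak a^*$ and $\nu\in\Lambda$ satisfy $\theta(\nu)\,\theta(\operatorname{Re}\lambda)\ge0$ for all $\theta\in\Theta$. Let $R$ be the local ring of $S$ at $\lambda$. Then $N_R$ is a direct summand of $F_\nu^*\otimes N_R(\nu)$.*

*Proof.* First, every prime $\mathfrak p=(\theta-c)$ with $\theta\in\Theta$ and $c>0$ is geometric. Indeed, it vanishes at $\tau\rho$, where $\tau=c/\theta(\rho)>0$. If $\tau\ge1$, apply Lemma 4.1. If $\tau<1$, then $\mathfrak p+2\rho$ is geometric by Lemma 4.1. Also $b_{2\rho}\notin\mathfrak p$, by Proposition 5.2 and Lemma 4.2. Now apply (T2).

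By (4.3), $b_\nu$ is defined at $\lambda$. By (T1), it suffices to show that $b_\nu\notin\mathfrak p$ for every height one prime $\mathfrak p$ vanishing at $\lambda$.

If $\mathfrak p$ is not of the form $(\theta-c)$ with $\theta\in\Theta$ and $c\in\mathbb Q$, then $\mathfrak p$ and $\mathfrak p+\nu$ are geometric by Lemma 4.1, and (T2) applies. So let $\mathfrak p=(\theta-c)$.

*Case $c>0$.* Then $\theta(\nu)\ge0$. Both $\mathfrak p$ and $\mathfrak p+\nu$ are geometric by the first paragraph, and (T2) applies.

*Case $c=0$.* Apply Lemma 4.2 at the origin, using (4.3) and Proposition 5.3.

*Case $c<0$.* We use duality. Transposition with respect to $\omega=f^{2\rho}du\,da$ preserves $\mathfrak u\,\mathcal U(\mathfrak b)$ and sends $Y\in\mathfrak a$ to $-Y-2\rho(Y)$. Hence $\gamma(z^t)(s)=\gamma(z)(-s)$.

Let $R'$ be a localization of $S$, and let $z_1,\dots,z_r$ be free generators of $\mathbb D$. By Lemma 2.1, the $\mathcal D_X\otimes R'$-module corresponding to $N_{R'}(\mu)$ is resolved by the Koszul complex of the elements $z_i-\gamma(z_i)(s+\mu)$. So $\mathcal Ext^r(-,\mathcal D_X\otimes R')$, followed by transposition, changes the parameter $s+\mu$ to $-s-\mu$. This functor is additive and equivariant, and it replaces a tensor factor $F$ by $F^*$.

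The condition in (T1) is therefore invariant under $(s,\nu)\mapsto(-s,-\nu)$. This reduces us to the case $c>0$. ∎

## 7. Proof of Theorem C

Return to the real space $Z$. It is open and closed in $X(\mathbb R)$, and we extend functions by zero.

Choose a real embedding $\overline X$ as in §3 on which the split torus underlying $A_E$ acts freely with projective quotient. To construct it, take a fan as in §3 for the quotient of $X$ by that torus, and lift its ray generators Galois-equivariantly. Such lifts exist because the torus is split.

For an eigenfunction $u\ne0$ with parameter $\lambda$, the density $|u|^2|\omega|$ is $A_E$-invariant exactly when $\operatorname{Re}\lambda\in\mathfrak e$. In that case it is integrable modulo $A_E$ exactly when it is locally integrable on $\overline X(\mathbb R)$. Call an eigenfunction on $Z$ *discrete* if this holds for all its $\mathcal U(\mathfrak g)$-derivatives. Discrete eigenfunctions are moderate by Sobolev's inequality.

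Multiplicities are finite [KO], and $\mathbb D$ preserves square integrability of smooth vectors by Lemma 3.1. So every twisted discrete series yields a nonzero discrete eigenfunction. Conversely, such a function generates a unitary representation with an infinitesimal character. That representation is a direct sum of irreducibles, which are twisted discrete series with the same parameter.

Let $u\ne0$ be discrete with parameter $\lambda$. Consider the finitely many linear forms $\theta\in\Theta$ and $\nu\mapsto(w\nu)(Y_D)$. Let $\mathcal C\subset\mathfrak e$ be the open cone on which each of these forms that is nonzero at $\operatorname{Re}\lambda$ keeps its sign. Fix $\nu\in\mathcal C\cap\Lambda$, and let $R$ be the local ring of $S$ at $\lambda$.

Let $\mathcal N$ and $\mathcal N'$ be the $\mathcal D_X\otimes R$-modules corresponding to $N_R$ and $N_R(\nu)$. Theorem 6.1 gives a surjection $F_\nu^*\otimes\mathcal N'\to\mathcal N$. So there is a homomorphism $\mathcal N'\to\mathcal N$ whose specialization at $\lambda$ pulls $u$ back to a nonzero eigenfunction $u'$ on $Z$ with parameter $\lambda+\nu$.

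On each chart, $u'$ is obtained from $u$ by a differential operator with poles only on the boundary. So $u'$ is moderate. By Lemma 3.2(2), it remains to prove
$$\operatorname{ord}_pu>-\rho(Y_D)\ \Longrightarrow\ \operatorname{ord}_pu'>-\rho(Y_D).\tag{7.1}$$

After translating by an element of the complex group, we may work in an open set $U\times A'\times\mathbb C$ containing $p$. Here $A'$ is a torus, $D$ is given by $t=0$ in the last factor, and $Y=Y_D$ acts as $\vartheta=t\,\partial/\partial t$. Put
$$\mathcal A=\mathcal D(U)\otimes\mathbb C[A']\otimes R.$$
This ring is torsion-free over $R$, and it commutes with $t$ and $\vartheta$.

By Lemma 3.1 and the symbol argument of Lemma 2.1, $\mathcal D_{\log}\otimes_{\mathbb D}R$ is free over $\mathcal A[t]$ with basis $\mathbf h=(h_i)$. Write $\vartheta\mathbf h=J\mathbf h$, where $J=\sum_{k\ge0}J_kt^k$ is a matrix over $\mathcal A[t]$. Since $\vartheta$ commutes with the $h_i$, Lemma 3.1 gives
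$$\prod_w(J_0-a_w)=0,\qquad a_w=(ws-\rho)(Y).$$

Let $W_+=\{w:\operatorname{Re}(w\lambda)(Y)>0\}$, and let $W_-$ be its complement. The corresponding two factors of the polynomial above are coprime over $R$. They define complementary idempotents $\pi_\pm\in R[J_0]$.

A change of basis by $1+t^kM$ adds $kM+MJ_0-J_0M$ to $J_k$ and leaves the lower coefficients unchanged. On matrices with $M=\pi_-M\pi_+$, this operator in $M$ is annihilated by a polynomial with roots $k+a_w-a_{w'}$, where $w\in W_+$ and $w'\in W_-$. These roots are units of $R$, so the operator is invertible. After a change of basis over $\mathcal A[[t]]$, we may therefore assume
$$\pi_-J\pi_+=0.$$
Do the same for $\mathcal N'$, obtaining $J'$, $a'_w$, $W'_\pm$ and $\pi'_\pm$. Our choice of $\mathcal C$ gives $W_+\subset W'_+$.

In the new bases, the homomorphism $\mathcal N'\to\mathcal N$ is given by a matrix $C$ over $\mathcal A((t))$ satisfying
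$$t\,\frac{dC}{dt}=J'C-CJ.$$
Its block $C_{-+}=\pi'_-C\pi_+$ satisfies the same equation, with $\pi'_-J'\pi'_-$ and $\pi_+J\pi_+$ in place of $J'$ and $J$.

Suppose that this block has a nonzero lowest term $t^kM$. Then $kM+MJ_0-J'_0M=0$, so $M$ is killed by
$$\prod_{w\in W_+,\ w'\in W'_-}(k+a_w-a'_{w'}).$$
The linear forms $(ws)(Y)$ and $(w's)(Y)$ occurring here are distinct, since they take different values at $\lambda+\nu$. The product is thus a nonzero element of $R$. This contradicts torsion-freeness. Hence $C_{-+}=0$.

Now specialize at $\lambda$. Formal series in $t$ act on the separated completion, with respect to $\operatorname{ord}_p$, of the space of moderate germs at $p$. Property (3.3) remains valid there. Applying the new bases to $u$ and $u'$ gives vectors $\mathbf u$ and $\mathbf u'=C\mathbf u$ in this completion.

The vector $\pi_-\mathbf u$ satisfies a closed system with matrix $\pi_-J\pi_-$. So $\prod_{w\in W_-}(\vartheta-a_w(\lambda))$ raises its order by at least one. By (3.3), that order is either infinite or at most $-\rho(Y)$. The hypothesis of (7.1) excludes the latter, so $\pi_-\mathbf u=0$.

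Since $C_{-+}=0$, we get $\pi'_-\mathbf u'=0$. Thus $\mathbf u'$ satisfies the system with matrix $\pi'_+J'\pi'_+$. By (3.3), its order is infinite or equal to $\operatorname{Re}a'_w(\lambda)$ for some $w\in W'_+$. In both cases it exceeds $-\rho(Y)$. This proves (7.1) and Theorem C. ∎

## 8. Proofs of Theorems A and B

### Proof of Theorem A

The complexification of a complex spherical space $Z$ is the product of $Z$ and its complex conjugate. Parameters are therefore pairs $(\lambda_1,\lambda_2)$. The holomorphic and antiholomorphic Casimir operators are adjoint in every unitary representation. So the parameter of a twisted discrete series satisfies
$$\langle\lambda_1,\lambda_1\rangle=\overline{\langle\lambda_2,\lambda_2\rangle}.$$

By Theorem C, the same equation holds for $(\lambda_1+\nu_1,\lambda_2+\nu_2)$ whenever $(\nu_1,\nu_2)\in\mathcal C\cap\Lambda$. This set is Zariski dense in the rational subspace $\mathfrak e$. Comparing quadratic terms gives $|\nu_1|^2=|\nu_2|^2$ on $\mathfrak e$.

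If $\sigma$ is a spherical root of $Z$, then $(\sigma,0)$ is a spherical root of the complexification, and so lies in $\mathfrak e$. This is a contradiction, which proves (1).

The boundary degenerations $Z_I$ are unimodular complex spherical spaces with set of spherical roots $I$. By (1), all summands of (1.1) with $I\ne\emptyset$ vanish. Surjectivity of (1.1) gives (2). ∎

### Proof of Theorem B

Sufficiency is [DKKS, Theorem 12.1]. For necessity we use three results stated in the introduction of [HO], the first of which is due to Knop.

1. $\overline{G\mathfrak h^\perp}=\overline{G\mathfrak a^*}$, where $G$ is the complex group. In particular, generic elements of $\mathfrak h^\perp$ are semisimple.
2. There is a constant $c$ such that every $\pi\in\operatorname{supp}L^2(Z)$ satisfies one of two alternatives.
   - Its infinitesimal character has a representative $\kappa\in\rho_L+\mathfrak a^*$ with $|\langle\kappa,\alpha^\vee\rangle|<c$ for some root $\alpha$ outside $\mathfrak l$.
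   - It is attached to a semisimple coadjoint orbit $\mathcal O_\pi\subset i\mathfrak g_{\mathbb R}^*$ in the good range, whose elements $\xi$ have centralizer $\mathfrak g(\xi)$ conjugate to $\mathfrak l$. Its infinitesimal character is then $\xi+\rho_{\mathfrak g(\xi)}$.
3. Every element of the asymptotic cone of $\bigcup_\pi\mathcal O_\pi$ whose centralizer is conjugate to $\mathfrak l$ lies in the closure of $i\,G(\mathbb R)\mathfrak h_{\mathbb R}^\perp$.

Suppose that $Z$ has a discrete series with parameter $\lambda$. Then $A_E$ is trivial [KKOS1, §3.2], so the cone $\mathcal C$ of Theorem C is open in $\Lambda\otimes\mathbb R$. Shrink it to an open polyhedral cone all of whose elements have centralizer $\mathfrak l$. Let $q:\mathfrak g^*\to\mathfrak g^*/\!/G$ be the quotient map, and put $\Xi=q(i\mathfrak h_{\mathbb R}^\perp)$.

Fix $\nu\in\mathcal C\cap\Lambda$. Theorem C gives discrete series $\pi_n$ with infinitesimal character $-(\lambda+n\nu+\rho_L)$. Only the coroots of $\mathfrak l$ stay bounded on these weights. Counting the coroots with bounded values excludes the first alternative in (2) for large $n$.

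Choose $\xi_n\in\mathcal O_{\pi_n}$. Then $q(\xi_n/n)\to q(-\nu)$. There are finitely many conjugacy classes of real Cartan subalgebras, and $q$ is proper on each Cartan subspace. So we may assume that $\xi_n/n$ converges to an element conjugate to $-\nu$. By (3), $q(-\nu)\in\overline\Xi$. By scaling and density, $q(\mathcal C)\subset\overline\Xi$.

The set $q(\mathcal C)$ is semialgebraic of dimension $r$. The set $\Xi$ is semialgebraic of dimension at most $r$, by (1) and because $q$ can be given by polynomials that are real on $i\mathfrak g_{\mathbb R}^*$. Hence $\dim(\overline\Xi\setminus\Xi)<r$. It follows that $q(\mathcal C)\cap\Xi$ has dimension $r$, and so has nonempty interior in $\Xi$.

The inverse image of this interior is a nonempty open subset of $i\mathfrak h_{\mathbb R}^\perp$. By (1) it contains a nonempty open set of semisimple elements. These elements are conjugate into $\Lambda\otimes\mathbb R$, so they are $i$ times elliptic elements. ∎
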